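\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={420pt,660pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ab}{\bar a}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\av}[1]{\left[\!\left[#1\right]\!\right]_t}

\title{The heat equation for weakly coupled geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dolgopyat and Liverani showed that the energies of a lattice of geodesic flows in negative curvature converge, as the coupling tends to zero, to a degenerate conservative diffusion of non-gradient type. We prove the hydrodynamic limit of this diffusion and Fourier's law for its mean current, starting from local equilibrium, in every lattice dimension and for all times. Taken in succession, the two limits derive a nonlinear heat equation, with conductivity proportional to $T^{-3/2}$, from a Hamiltonian dynamics without noise. The proof compares two dual finite-volume variational problems borrowed from homogenization theory. It needs no control on how the spectral gap depends on the volume.
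\end{abstract}

\maketitle

\section{Introduction}

This paper derives the heat equation for a lattice of chaotic mechanical systems. Obtaining Fourier's law from Hamiltonian dynamics is a classical problem \cite{BLR}, and one approach divides it into two steps. First one sends the coupling between the sites to zero, which produces a Markov process for the energies. Then one takes the hydrodynamic limit of this process. Dolgopyat and Liverani \cite{DL} carried out the first step for geodesic flows on negatively curved manifolds. To our knowledge the second step has remained open, and our main result completes it.

The process found in \cite{DL} is a reversible diffusion of non-gradient type. The standard method for such systems \cite{Var,Qua} requires a spectral gap of order $\ell^{-2}$ in boxes of side $\ell$. Here two neighbors with total energy $S$ relax at a rate of order $S^{-3/2}$, so hot sites are almost decoupled from their surroundings. The Dirichlet form therefore does not dominate that of the corresponding gradient model, and we know of no such bound on the gap.

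Our starting point is the work of Giunti, Gu and Mourrat \cite{GGM}, who brought to particle systems a method from elliptic homogenization \cite{AS,AKM}. They enclose the diffusion matrix between two finite-volume variational quantities on configuration space, $\nu$ of Dirichlet type and $\nu^*$ of Neumann type, and show that the two become convex dual in large boxes. We use the same pair out of equilibrium. The quantity $\nu$ bounds from above the current that a given entropy dissipation can carry. The quantity $\nu^*$ bounds from below the dissipation caused by a temperature gradient. When the two are dual, these bounds match, and the entropy relative to local equilibrium obeys a Gronwall inequality.

The main difficulty is to prove the duality. The argument of \cite{GGM} relies on uniform ellipticity. We instead average a Neumann maximizer over translations, obtain a closed form in a weighted $L^2$ space, and apply an Ornstein--Uhlenbeck semigroup to it. This semigroup is unrelated to the dynamics, but it preserves closed forms, and by hypercontractivity it removes the degenerate weight in an arbitrarily short time. The unweighted problem is then solved by a Laguerre expansion. In contrast with \cite{GGM}, we obtain no rate of convergence.

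Several earlier works are close to ours. The two-step program was proposed for billiards by Gaspard and Gilbert \cite{GG}, and Liverani and Olla \cite{LO} proved its first step for anharmonic oscillators with noise. Spectral gaps for energy exchange models were studied in \cite{GKS,Sas}. For energy diffusions, Liverani, Olla and Sasada \cite{LOS} considered equilibrium fluctuations under a spectral gap assumption. Heat equations have also been derived for coupled maps \cite{BK} and for a harmonic chain driven by an external chaotic force \cite{CLO}; for dilute gases, see \cite{DHM}. The models of \cite{GG,LO} are not covered here, because their mobility grows faster than the energy. We also say nothing about geodesic flows at fixed coupling.

As for the methods, the relative entropy argument is due to Yau \cite{Yau} and was extended to a non-gradient model in \cite{FUY}. Funaki, Gu and Wang \cite{FGW} combined it with the approach of \cite{GGM} for non-degenerate exclusion processes. Estimating the current and the dissipation separately is the scheme of Sandier and Serfaty \cite{SS}, applied to a gradient particle system in \cite{FS}. Savu \cite{Savu} analyzed unweighted closed forms through orthogonal polynomials and the Fourier transform. Our Laguerre identity is a form of the known duality between the Brownian energy process and the inclusion process \cite{GKRV,FG}.

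Section~\ref{s.main} states the results. Section~\ref{s.func} contains the smoothing estimates and the description of closed forms. The duality of $\nu$ and $\nu^*$ is proved in Section~\ref{s.dual}, and the hydrodynamic limit in Section~\ref{s.hydro}. Two appendices treat the basic properties of the diffusion and check our assumptions for geodesic flows.

\section{Notation and main result}\label{s.main}

Fix integers $d\ge1$ and $n\ge3$, and set $\gamma:=n/2$. Fix also $\alpha\in(0,1)$ and a smooth symmetric function $a:(0,\infty)^2\to(0,\infty)$ with two properties:
\begin{itemize}
\item \emph{homogeneity}: $a(\lambda r,\lambda s)=\lambda^\alpha a(r,s)$ for all $\lambda>0$;
\item \emph{two-sided bounds}: for some $\Lambda<\infty$,
\begin{equation}\label{e.a}
\Lambda^{-1}rs(r+s)^{\alpha-2}\le a(r,s)\le\Lambda\,rs(r+s)^{\alpha-2}.
\end{equation}
\end{itemize}
For geodesic flows, $n$ is the dimension of the manifold and $\alpha=1/2$.

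A configuration $\eta$ assigns an energy $\eta_x>0$ to each site. A bond is a pair $b=(x,y)$ with $y=x+\e_i$ for some $i$. For such a bond and $p\in\R^d$, we write
\[
\nabla_b:=\partial_{\eta_y}-\partial_{\eta_x},\qquad a_b:=a(\eta_x,\eta_y),\qquad p_b:=p_i.
\]
In the cube $Q_N:=\{1,\dots,N\}^d$, the \emph{energy diffusion} has generator
\begin{equation}\label{e.gen}
\mathcal Lu:=\sum_{b\subset Q_N}\varrho^{-1}\nabla_b(\varrho\,a_b\nabla_bu),\qquad \varrho(\eta):=\prod_{x\in Q_N}\eta_x^{\gamma-1}.
\end{equation}
It conserves the total energy. Let $\rho_c(r):=r^{c-1}e^{-r}/\Gamma(c)$, and let $\pi$ be the product measure with marginal density $\rho_\gamma$, on $Q_N$ or on $\Z^d$. For $T>0$, let $\pi_T$ be the law of $T\eta$ under $\pi$. These measures are reversible. For a positive function $T$ on $[0,1]^d$, let $\pi^N_T$ be the law of $(T(x/N)\eta_x)_{x\in Q_N}$ under $\pi$.

We next define the conductivity. Set $\tau_zF(\eta):=F(\eta_{z+\cdot})$. A \emph{stationary form} is a family of functions $\omega=(\omega_b)$, indexed by the bonds of $\Z^d$, such that $\omega_{z+b}=\tau_z\omega_b$. With $b_i:=(0,\e_i)$, let $\cH_a$ be the Hilbert space of stationary forms with norm
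\[
\|\omega\|_a^2:=\sum_{i=1}^d\pi[a_{b_i}\omega_{b_i}^2].
\]
It contains $\R^d$, viewed as the space of constant forms. Let $\cC$ be the linear span of the spaces $C^\infty_c((0,\infty)^U)$, where $U\subset\Z^d$ is finite. For a local function $\Phi$, set $(D\Phi)_b:=\sum_z\nabla_b\tau_z\Phi$. By the symmetries of the lattice, there is a number $\ab$ such that
\begin{equation}\label{e.abar}
\inf_{\Phi\in\cC}\|p+D\Phi\|_a^2=\ab|p|^2\qquad\text{for all }p\in\R^d.
\end{equation}
Translation invariance gives $\pi[(D\Phi)_b]=0$, whence $\pi[1/a_b]^{-1}\le\ab\le\pi[a_b]$. Since $\gamma>1$, we have $\pi[1/a_b]<\infty$, and so $0<\ab<\infty$.

Let $T_0$ be a smooth positive function on $\R^d$ that is even and $2$-periodic in each coordinate. By the maximum principle and classical parabolic theory \cite{LSU}, the equation
\begin{equation}\label{e.heat}
\gamma\,\partial_tT=\nabla\cdot(\kappa(T)\nabla T),\qquad \kappa(T):=\ab\,T^{\alpha-2},
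\end{equation}
has a unique smooth positive periodic solution $(T_t)_{t\ge0}$ starting from $T_0$. By symmetry, it satisfies the Neumann condition on the boundary of $[0,1]^d$.

Let $\mu_t=f_t\pi$ be the law of the energy diffusion in $Q_N$ at time $N^2t$. The mean current through a bond is
\[
j_b(t):=-\pi[a_b\nabla_bf_t].
\]
This is the expected drift of energy from $x$ to $y$, written after an integration by parts. For a smooth vector field $\zeta$ on $[0,\infty)\times[0,1]^d$ and $b=(x,x+\e_i)$, set $\zeta_b(s):=\zeta_i(s,x/N)$ and
\[
\cJ(t,\zeta):=N^{1-d}\int_0^t\sum_{b\subset Q_N}\zeta_b(s)\,j_b(s)\,ds.
\]
We denote relative entropy by $H$.

\begin{theorem}\label{t.main}
Assume that $H(\mu_0\,|\,\pi^N_{T_0})=o(N^d)$. Then for every $t_0<\infty$,
\begin{equation}\label{e.main1}
\lim_{N\to\infty}\ \sup_{t\le t_0}N^{-d}H(\mu_t\,|\,\pi^N_{T_t})=0.
\end{equation}
Moreover, for every $t\ge0$, continuous function $\phi$ and smooth vector field $\zeta$,
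\begin{gather}
\lim_{N\to\infty}\mu_t\Big[\Big|N^{-d}\sum_{x\in Q_N}\phi(x/N)\eta_x-\gamma\int_{[0,1]^d}\phi\,T_t\Big|\Big]=0,\label{e.main2}\\
\lim_{N\to\infty}\cJ(t,\zeta)=-\int_0^t\int_{[0,1]^d}\kappa(T)\nabla T\cdot\zeta.\label{e.main3}
\end{gather}
\end{theorem}

To state the mechanical consequence, let $M$ be a closed connected smooth Riemannian manifold of dimension $n\ge3$ and strictly negative curvature. Let $V\in C^\infty(M\times M)$ be symmetric and not of the form $U(\mathsf q)+U(\mathsf q')$. On $(T^*M)^{Q_N}$, consider the flow of the Hamiltonian
\begin{equation}\label{e.ham}
\sum_{x\in Q_N}\frac12|\mathsf p_x|^2+\ep\sum_{(x,y)\subset Q_N}V(\mathsf q_x,\mathsf q_y).
\end{equation}
At time zero the sites are independent, $\mathsf q_x$ is uniform on $M$, and $\mathsf p_x$ is Maxwellian at temperature $T_0(x/N)$. There is no other randomness.

\begin{corollary}\label{c.ham}
There exists $\ab=\ab(M,V,d)\in(0,\infty)$ such that, if $T$ solves
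\[
\tfrac n2\,\partial_tT=\ab\,\nabla\cdot(T^{-3/2}\nabla T)
\]
with initial condition $T_0$, then for all $t\ge0$, $\delta>0$ and continuous $\phi$,
\[
\lim_{N\to\infty}\limsup_{\ep\to0}\ \mathbb P\Big[\Big|N^{-d}\sum_{x\in Q_N}\phi(x/N)\,|\mathsf p_x(N^2t/\ep^2)|^2-n\int_{[0,1]^d}\phi\,T_t\Big|\ge\delta\Big]=0.
\]
\end{corollary}

\subsection{Canonical measures and Sobolev spaces}
For a cube $Q$ of side at least $2$, the empirical temperature is
\[
\theta_Q:=\frac1{\gamma|Q|}\sum_{x\in Q}\eta_x.
\]
We write $\la\cdot\ra_{Q,\theta}$ for the expectation under $\pi$ conditioned on the open simplex $\Sigma_{Q,\theta}:=\{\theta_Q=\theta\}\subset(0,\infty)^Q$. A basic property of gamma variables is that
\begin{equation}\label{e.indep}
\text{under $\pi$, the vector $(\theta\eta_x/\theta_Q)_{x\in Q}$ has law $\la\cdot\ra_{Q,\theta}$ and is independent of $\theta_Q$.}
\end{equation}
Let $H^1(Q,\theta)$ be the space of square-integrable, weakly differentiable functions on $\Sigma_{Q,\theta}$ such that
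\[
\cE_{Q,\theta}(u):=\sum_{b\subset Q}\la a_b(\nabla_bu)^2\ra_{Q,\theta}<\infty.
\]
Smooth functions with compact support are dense in this space, by Lemma~\ref{l.cut}.

\section{Functional inequalities}\label{s.func}

This section first records a Poincar\'e inequality whose constant may depend arbitrarily on the volume. It then proves the smoothing estimates and uses them to describe the closed forms in $\cH_a$.

\subsection{Poincar\'e inequality in a fixed cube}

\begin{proposition}\label{p.poinc}
For every cube $Q$ and $K<\infty$, there is $C(Q,K)<\infty$ such that for all $\theta\le K$ and $u\in H^1(Q,\theta)$,
\[
\big\la(u-\la u\ra_{Q,\theta})^2\big\ra_{Q,\theta}\le C(Q,K)\,\cE_{Q,\theta}(u).
\]
\end{proposition}

\begin{proof}
We may take $u$ smooth with compact support. The canonical measure is the law of $\eta_x=|v_x|^2/2$, where $v$ is uniform on a sphere in $(\R^n)^Q$. For $b=(x,y)$, the rotation fields $Z_b^{jk}:=v_x^j\partial_{v_y^k}-v_y^k\partial_{v_x^j}$ satisfy
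\[
\sum_{j,k}(Z_b^{jk}u)^2=4\eta_x\eta_y(\nabla_bu)^2\le C(Q,K)\,a_b(\nabla_bu)^2.
\]
A rotation generated by one of these fields thus moves $u$ by at most $C\cE_{Q,\theta}(u)^{1/2}$ in $L^2$. The pairs of coordinates involved form a connected graph, so every element of $SO(n|Q|)$ is a product of a bounded number of such rotations. The triangle inequality and an average over Haar measure give the result.
\end{proof}

\subsection{Smoothing estimates}
For a bond $b=(x,y)$ of $\Z^d$, set
\[
\pi^b:=\gamma^{-2}\eta_x\eta_y\,\pi,\qquad w:=(\eta_x+\eta_y)^{\alpha-2}.
\]
By \eqref{e.a}, the measures $a_b\pi$ and $w\pi^b$ are comparable. The measure $\pi^b$ is a product, with marginals $\rho_{\gamma+1}$ at $x$ and $y$, and $\rho_\gamma$ elsewhere. It is therefore the law of $(|v_z|^2/2)_z$, where the $v_z$ are independent standard Gaussian vectors, of dimension $n+2$ for $z\in b$ and of dimension $n$ otherwise. With $v'$ an independent copy of $v$, consider the Ornstein--Uhlenbeck semigroup
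\[
P_t^bF(v):=\mathbb E\big[F(e^{-t}v+\sqrt{1-e^{-2t}}\,v')\big].
\]
It commutes with the rotations of each $v_z$, so it acts on functions of $\eta$.

\begin{proposition}\label{p.smooth}
For every $t>0$, there is $C_t<\infty$ such that
\begin{align}
\|P_t^bF\|_{L^2(\pi^b)}&\le C_t\|F\|_{L^2(w\pi^b)},\label{e.sm1}\\
\|P_t^bF\|_{L^2(w\pi^b)}&\le C_t\|F\|_{L^2(\pi^b)}.\label{e.sm2}
\end{align}
Moreover, if $F\in L^2(w\pi^b)$, then $P_t^bF\to F$ weakly in $L^2(w\pi^b)$ as $t\to0$.
\end{proposition}

\begin{proof}
All moments of $1/w$ are finite. By H\"older's inequality, $L^2(w\pi^b)$ thus embeds continuously in $L^r(\pi^b)$ for every $r\in[1,2)$. Nelson's hypercontractive inequality \cite{Nel} states that $P_t^b$ is a contraction from $L^r(\pi^b)$ to $L^2(\pi^b)$ for $r=1+e^{-2t}$. This proves \eqref{e.sm1}.

By Jensen's inequality and the symmetry of $P_t^b$,
\begin{equation}\label{e.jensen}
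\pi^b[w(P_t^bF)^2]\le\pi^b[F^2P_t^bw].
\end{equation}
The weight $w$ is a multiple of $|(v_x,v_y)|^{2\alpha-4}$, a function on $\R^{2n+4}$. This function is the sum of a Lebesgue integrable function and a bounded one. Hence $P_t^bw$ is bounded, and \eqref{e.sm2} follows.

The same function is superharmonic, because $4-2\alpha\le2n+2$. A Gaussian average is a mixture of spherical averages, so
\[
P_t^bw(v)\le w(e^{-t}v)\le e^{4t}w(v).
\]
By \eqref{e.jensen}, the family $(P_t^bF)_{t\le1}$ is bounded in $L^2(w\pi^b)$. It converges to $F$ in $L^1(\pi^b)$, and this identifies its weak limit.
\end{proof}

\subsection{Closed forms}
Define the Laguerre polynomials $L_k^c$ by the Rodrigues formula $\rho_cL_k^c=(-\partial)^k\rho_{c+k}$. They form an orthogonal basis of $L^2(\rho_c)$. For a finitely supported $k:\Z^d\to\{0,1,\dots\}$, let $|k|:=\sum_zk_z$ and
\[
L_k:=\prod_zL^\gamma_{k_z}(\eta_z),\qquad
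L_k^b:=\prod_{z\in b}L^{\gamma+1}_{k_z}(\eta_z)\prod_{z\notin b}L^\gamma_{k_z}(\eta_z).
\]
These are orthogonal bases of $L^2(\pi)$ and $L^2(\pi^b)$ respectively. As a function of $v$, the polynomial $L_k^b$ lies in the Wiener chaos of order $2|k|$, so
\begin{equation}\label{e.eig}
P_t^bL_k^b=e^{-2t|k|}L_k^b.
\end{equation}

\begin{lemma}\label{l.lag}
Let $F$ be a local $C^1$ function such that $F$ and its gradient are bounded by a polynomial, and set $\widehat F(k):=\pi[FL_k]$. For every bond $b=(x,y)$,
\[
\pi^b[L_k^b\,\nabla_bF]=\widehat F(k+\delta_y)-\widehat F(k+\delta_x).
\]
\end{lemma}

\begin{proof}
Put $A_j:=\rho_\gamma L_j^\gamma$ and $B_j:=\rho_{\gamma+1}L_j^{\gamma+1}$. The Rodrigues formula gives $-B_j'=A_{j+1}$. Together with $\rho_{c+1}=\rho_c-\rho_{c+1}'$, it also gives $B_j=A_j+A_{j+1}$. Therefore
\[
-\nabla_b\big(B_i(\eta_x)B_j(\eta_y)\big)=A_i(\eta_x)A_{j+1}(\eta_y)-A_{i+1}(\eta_x)A_j(\eta_y).
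\]
We take $i=k_x$, $j=k_y$ and integrate by parts, using $B_j(0)=0$.
\end{proof}

Let $\cH_0$ be the space of stationary forms with the unweighted norm given by $\|\omega\|_0^2:=\sum_i\pi^{b_i}[\omega_{b_i}^2]$. For $\omega$ in $\cH_0$ or $\cH_a$ and $m\ge1$, we define a discrete vector field $\omega^{(m)}$ on the lattice $(\Z^d)^m$. On the edge that starts at $(x_1,\dots,x_m)$ and moves $x_j$ to $x_j+\e_i$, its value is
\[
\pi^b[L_k^b\,\omega_b],\qquad\text{where } b=(x_j,x_j+\e_i)\text{ and }k=\sum_{l\ne j}\delta_{x_l}.
\]
This is a continuous linear functional on both spaces. We call $\omega$ \emph{closed} if every $\omega^{(m)}$ has zero circulation around every elementary square of $\Z^{dm}$. By Lemma~\ref{l.lag}, the same construction applied to $(\nabla_bF)_b$ produces the discrete gradient of $(x_1,\dots,x_m)\mapsto\widehat F(\sum_l\delta_{x_l})$, whose circulations vanish.

\begin{proposition}\label{p.closed}
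Every closed form in $\cH_a$ belongs to $\R^d+\overline{D\cC}$, where the closure is taken in $\cH_a$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the linear span of $\R^d$ and of the forms $DL_k$ with $|k|\ge2$.

\emph{Step 1. Every closed $\omega\in\cH_0$ lies in the closure of $\mathcal P$ in $\cH_0$.}
We decompose $\omega$ orthogonally according to the degree $|k|$ in the bases $(L_k^b)$. The part of degree zero is a constant form. It suffices to approximate the part of degree $m-1$ for each $m\ge2$.

This part is encoded by $\omega^{(m)}$, which is invariant under permutations of the $m$ points and under their simultaneous translation. We view the components $\omega^{(m)}_e$, indexed by the basis vectors $e$ of $\Z^{dm}$, as functions on the quotient group
\[
\Gamma_m:=(\Z^d)^m/\Z^d\simeq\Z^{d(m-1)}.
\]
For $|k|=m-1$, the norms of the $L_k^b$ take finitely many values, and each $k$ has at most $(m-1)!$ orderings. On forms of degree $m-1$, the norm of $\cH_0$ is thus equivalent to the $\ell^2(\Gamma_m)$ norm of $\omega^{(m)}$.

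Subtract from $\omega^{(m)}$ its projection on the closure of the gradients of finitely supported functions on $\Gamma_m$. Let $(r_e)$ be the Fourier transform of the remainder, and let $\lambda_e$ be the symbol of the difference operator in direction $e$. Closedness and orthogonality give
\[
\lambda_er_{e'}=\lambda_{e'}r_e\qquad\text{and}\qquad\sum_e\overline{\lambda_e}\,r_e=0.
\]
Hence $r_{e'}\sum_e|\lambda_e|^2=0$. Since $m\ge2$, the sum is positive almost everywhere, and the remainder vanishes.

So $\omega^{(m)}$ is a limit of gradients of finitely supported functions on $\Gamma_m$. By averaging, we may take these functions symmetric under permutations. Any such function can be written as $\sum_z\widehat\Phi(\sum_l\delta_{x_l+z})$, where $\Phi$ is a finite combination of the $L_k$ with $|k|=m$: it is enough to choose one $k$ in each translation class. By Lemma~\ref{l.lag}, the form $D\Phi$ has degree $m-1$ and $(D\Phi)^{(m)}$ is the gradient in question.

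\emph{Step 2. Removing the weight.}
Set $(P_t\omega)_b:=P_t^b\omega_b$. By \eqref{e.eig} and symmetry,
\[
(P_t\omega)^{(m)}=e^{-2t(m-1)}\omega^{(m)}.
\]
Thus $P_t$ preserves closed forms and maps $\mathcal P$ into itself.

Let $\omega\in\cH_a$ be closed. By \eqref{e.sm1}, $P_t\omega$ is a closed form in $\cH_0$. By Step~1, it is a limit in $\cH_0$ of elements of $\mathcal P$. By \eqref{e.sm2}, $P_{2t}\omega$ is then a limit in $\cH_a$ of elements of $\mathcal P$. The subspace $\R^d+\overline{D\cC}$ is closed, and it contains $\mathcal P$ by Lemma~\ref{l.cut}. It therefore contains $P_{2t}\omega$, and also the weak limit $\omega$.
\end{proof}

\section{Dual variational quantities}\label{s.dual}

We now adapt the quantities $\nu$ and $\nu^*$ of \cite{GGM} to the energy diffusion. There, $\nu^*$ prescribes a constant flux. We prescribe instead a flux that vanishes at low energies and has bounded divergence, so that it can be controlled out of equilibrium.

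\subsection{A reference flux}
Let $g(r):=1-e^{-r}$. Writing $S=r+s$, set
\[
Y(r,s):=(rs)^{1-\gamma}\int_0^r\big(g(S-t)-g(t)\big)\big(t(S-t)\big)^{\gamma-1}\,dt,\qquad Y_b:=Y(\eta_x,\eta_y).
\]
The integrand is odd about $S/2$, so $Y$ is symmetric. If $t\le r\le s$, then $t(S-t)\le rs$ and $0\le g(S-t)-g(t)\le e^{-t}$. With \eqref{e.a}, this gives
\begin{equation}\label{e.Ybound}
0\le Y(r,s)\le\min(r,s,1),\qquad \frac{Y(r,s)^2}{a(r,s)}\le2\Lambda(r+s)^{1-\alpha}.
\end{equation}
By construction, $\varrho^{-1}\nabla_b(\varrho Y_b)=g(\eta_x)-g(\eta_y)$. Hence, for $b=(x,y)\subset Q$,
\begin{equation}\label{e.ibp}
\la Y_b\nabla_bu\ra_{Q,\theta}=\big\la(g(\eta_y)-g(\eta_x))\,u\big\ra_{Q,\theta}.
\end{equation}
By density and \eqref{e.Ybound}, this holds when $u$ belongs to $H^1(Q,\theta)$ or is the square of such a function. Taking $u=\eta_y$ shows that $\pi_\theta[Y_b]$ is the covariance of $\eta_y$ and $g(\eta_y)$ under $\pi_\theta$. Thus
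\begin{equation}\label{e.sigma}
G(\theta):=\pi_\theta[g(\eta_x)]=1-(1+\theta)^{-\gamma},\qquad
\sigma(\theta):=\pi_\theta[Y_b]=\theta^2G'(\theta)>0.
\end{equation}

\subsection{The quantities $\nu$ and $\nu^*$}
For $p,q\in\R^d$, define
\begin{align*}
\nu(Q,\theta,p)&:=\inf_\phi\frac1{|Q|}\sum_{b\subset Q}\Big\la\frac12a_b(p_b+\nabla_b\phi)^2\Big\ra_{Q,\theta},\\
\nu^*(Q,\theta,q)&:=\sup_{u\in H^1(Q,\theta)}\frac1{|Q|}\sum_{b\subset Q}\Big\la q_bY_b\nabla_bu-\frac12a_b(\nabla_bu)^2\Big\ra_{Q,\theta}.
\end{align*}
The infimum is over the functions $\phi\in\cC$ that depend only on interior sites of $Q$, meaning sites whose neighbors all lie in $Q$.

\begin{theorem}\label{t.dual}
As $\ell\to\infty$, locally uniformly in $\theta>0$ and $p,q\in\R^d$,
\[
\nu(Q_\ell,\theta,p)\to\frac12\ab\theta^\alpha|p|^2,\qquad
\nu^*(Q_\ell,\theta,q)\to\frac{\sigma(\theta)^2|q|^2}{2\ab\theta^\alpha}.
\]
\end{theorem}

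We begin with competitors for $\nu$ that work at all temperatures at once.

\begin{lemma}\label{l.primal}
Let $\delta>0$. There is $C_\delta<\infty$ such that every sufficiently large cube $Q$ carries smooth functions $\Psi_{Q,p}$ on $(0,\infty)^Q$ with the following properties. They are linear in $p$ and homogeneous of degree one in $\eta$, they satisfy $|\partial_{\eta_x}\Psi_{Q,p}|\le C_\delta|p|$, their restriction to each simplex is admissible for $\nu$, and
\[
\frac1{|Q|}\sum_{b\subset Q}\big\la a_b(p_b+\nabla_b\Psi_{Q,p})^2\big\ra_{Q,\theta}\le(\ab+\delta)\theta^\alpha|p|^2\qquad\text{for all }\theta>0.
\]
\end{lemma}

\begin{proof}
The projection of $p$ on $\overline{D\cC}$ is linear in $p$. We can thus choose $\Phi_p\in\cC$, linear in $p$, with $\|p+D\Phi_p\|_a^2\le(\ab+\delta/2)|p|^2$. Let $U$ be a finite set containing the sites on which these functions depend, and set
\[
\Psi_{Q,p}(\eta):=\theta_Q\sum_z(\tau_z\Phi_p)(\eta/\theta_Q),
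\]
where the sum is over those $z$ for which $z+U$ consists of interior sites of $Q$. The bound on the derivatives holds because $\partial_{\eta_x}\theta_Q=(\gamma|Q|)^{-1}$ and the functions $\Phi_p$, $\partial_{\eta_y}\Phi_p$ and $\eta_y\partial_{\eta_y}\Phi_p$ are bounded.

By homogeneity, it suffices to prove the last inequality for $\theta=1$. Since $\nabla_b\theta_Q=0$ for $b\subset Q$, we have $\nabla_b\Psi_{Q,p}=(D\Phi_p)_b$ on $\Sigma_{Q,1}$, except for bonds within a bounded distance of the boundary. Those bonds form a vanishing proportion. For the others, the integrand is a translate of one of $d$ continuous local functions bounded by $C(\eta_x+\eta_y)^\alpha$. It is uniformly integrable, since $\alpha<1$. By \eqref{e.indep} and the law of large numbers, the left side converges to $\|p+D\Phi_p\|_a^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dual}]
Write $Q=Q_\ell$. Lemma~\ref{l.primal} gives the upper bound for $\nu$. Steps~1 to~3 give the upper bound for $\nu^*$ along an arbitrary sequence $(\theta_\ell,q_\ell)\to(\theta,q)$ with $\theta>0$. We may assume that $\nu^*(Q,\theta_\ell,q_\ell)$, which is bounded by \eqref{e.Ybound}, converges.

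\emph{Step 1. Passing to the product measure.}
Choose $u\in C_c^\infty(\Sigma_{Q,\theta_\ell})$ at which the functional defining $\nu^*$ is nonnegative and within $1/\ell$ of its supremum. By \eqref{e.Ybound} and the Cauchy--Schwarz inequality, $\cE_{Q,\theta_\ell}(u)\le C|Q|$. Extend $u$ to $(0,\infty)^Q$ as a homogeneous function of degree one. Its gradient is then bounded and homogeneous of degree zero. By \eqref{e.indep} and $\pi[\theta_Q^\alpha]\le1$,
\[
\la a_b(\nabla_bu)^2\ra_{Q,\theta_\ell}\ge\theta_\ell^\alpha\,\pi[a_b(\nabla_bu)^2],\qquad
\la Y_b\nabla_bu\ra_{Q,\theta_\ell}=\pi[Y_b(\theta_\ell\eta/\theta_Q)\nabla_bu].
\]
Since $Y$ is bounded and continuous and $\pi[1/a_b]<\infty$,
\[
\pi\big[a_b^{-1}\big(Y_b(\theta_\ell\eta/\theta_Q)-Y_b(\theta\eta)\big)^2\big]\to0.
\]
This expectation is the same for all $b\subset Q$. Now define the stationary form
\begin{equation}\label{e.omega}
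\omega^\ell_b:=\frac1{|Q|}\sum_{z\,:\,b\subset z+Q}\nabla_b\tau_zu.
\end{equation}
By the Cauchy--Schwarz inequality, $\|\omega^\ell\|_a^2\le|Q|^{-1}\sum_{b\subset Q}\pi[a_b(\nabla_bu)^2]\le C$. Let $\omega$ be a weak limit point in $\cH_a$. The estimates above and the lower semicontinuity of the norm give
\begin{equation}\label{e.limit}
\lim_{\ell\to\infty}\nu^*(Q,\theta_\ell,q_\ell)\le\sum_{i=1}^dq_i\,\pi[Y_{b_i}(\theta\eta)\,\omega_{b_i}]-\frac12\theta^\alpha\|\omega\|_a^2.
\end{equation}

\emph{Step 2. The form $\omega$ is closed.}
Fix an elementary square of $\Z^{dm}$. The circulation around it involves at most four bonds of $\Z^d$. By Lemma~\ref{l.lag}, a translate $z$ in \eqref{e.omega} contributes nothing to the circulation if $z+Q$ contains all of these bonds. It also contributes nothing if $z+Q$ contains none of them. Only $O(\ell^{d-1})$ translates remain. The circulation of $(\omega^\ell)^{(m)}$ is therefore at most
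\[
\frac C{|Q|}\,\ell^{(d-1)/2}\Big(\sum_{b\subset Q}\pi[a_b(\nabla_bu)^2]\Big)^{1/2}\le C\ell^{-1/2}
\]
in absolute value, and it vanishes in the weak limit.

\emph{Step 3. The upper bound for $\nu^*$.}
By Proposition~\ref{p.closed}, $\omega\in p+\overline{D\cC}$ for some $p\in\R^d$, so $\|\omega\|_a^2\ge\ab|p|^2$. Let $\Phi\in\cC$ and let $B$ be a large box centered at the origin. Translation invariance and \eqref{e.ibp} give
\[
\pi[Y_{b_i}(\theta\eta)(D\Phi)_{b_i}]=\theta\sum_{z\in B}\pi\big[\big(g(\theta\eta_{z+\e_i})-g(\theta\eta_z)\big)\Phi\big]=0,
\]
because the sum telescopes to sites on which $\Phi$ does not depend. The right side of \eqref{e.limit} is thus at most
\[
\sigma(\theta)\,q\cdot p-\frac12\ab\theta^\alpha|p|^2\le\frac{\sigma(\theta)^2|q|^2}{2\ab\theta^\alpha}.
\]

\emph{Step 4. The lower bounds.}
If $\phi$ is admissible for $\nu$, then $\sum_{b\subset Q}q_b\la Y_b\nabla_b\phi\ra_{Q,\theta}=0$. Indeed, by \eqref{e.ibp} this sum telescopes to boundary sites, and these are exchangeable given the interior sites. Testing $\nu^*$ with $\sum_x(p\cdot x)\eta_x+\phi$ yields
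\[
\nu(Q,\theta,p)+\nu^*(Q,\theta,q)\ge(1-\ell^{-1})\la Y_b\ra_{Q,\theta}\;p\cdot q.
\]
By \eqref{e.indep}, $\la Y_b\ra_{Q,\theta}\to\sigma(\theta)$ locally uniformly. We choose $\sigma(\theta)q=\ab\theta^\alpha p$, and each lower bound follows from the opposite upper bound.
\end{proof}

\section{Hydrodynamic limit}\label{s.hydro}

The proof of Theorem~\ref{t.main} takes four steps. Throughout, $t\le t_0$ and $\beta:=1/T$.

\subsection{Step 1: setup}
Define the normalized relative entropy and dissipation by
\[
h(t):=N^{-d}H(\mu_t\,|\,\pi^N_{T_t}),\qquad
\cI(t):=4N^{2-d}\int_0^t\sum_{b\subset Q_N}\pi\big[a_b(\nabla_b\sqrt{f_s})^2\big]\,ds.
\]
With $\beta_x:=\beta(t,x/N)$, we have
\begin{equation}\label{e.h}
N^dh(t)=H(\mu_t\,|\,\pi)+\sum_{x\in Q_N}\big((\beta_x-1)\mu_t[\eta_x]-\gamma\log\beta_x\big).
\end{equation}
Recall the entropy inequality $\mu[F]\le H(\mu\,|\,\mu')+\log\mu'[e^F]$. At time zero, it bounds the mean total energy by $CN^d$. By conservation of energy, \eqref{e.h} and Lemma~\ref{l.dyn},
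\begin{equation}\label{e.apriori}
N^{-d}\sum_{x\in Q_N}\mu_t[\eta_x]+h(t)+\cI(t)\le C.
\end{equation}
For any functions $\xi_b(s,\eta)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e.CS}
\Big|N^{1-d}\int_0^t\sum_b\pi[a_b\xi_b\nabla_bf_s]\,ds\Big|^2\le\cI(t)\;N^{-d}\int_0^t\sum_b\mu_s[a_b\xi_b^2]\,ds.
\end{equation}

We tile $Q_N$, except for $O(\ell N^{d-1})$ leftover sites, with disjoint cubes $Q$ of side $\ell$, called blocks. We choose a point $X_Q\in Q/N$ for each block. From now on, $o(1)$ denotes a quantity that tends to zero, uniformly in $t\le t_0$, as $N\to\infty$ and then $\ell\to\infty$. For functions $F_Q(s,\eta)$, write
\[
\av{F}:=\int_0^t\frac{\ell^d}{N^d}\sum_Q\mu_s[F_Q(s,\cdot)]\,ds.
\]
Inside this bracket, $\theta$ stands for $\theta_Q$, and macroscopic functions are evaluated at $(s,X_Q)$.

A bond contained in no block is called exterior. The proportion of such bonds is $O(1/\ell+\ell/N)$. For $\lambda\in(0,1)$ and $K>1$, H\"older's inequality and \eqref{e.apriori} give
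\begin{gather}
N^{-d}\sum_{(x,y)\text{ exterior}}\mu_t[(\eta_x+\eta_y)^\lambda]=o(1),\label{e.ext}\\
\av{\theta^\lambda\mathbf 1_{\{\theta\notin[1/K,K]\}}}\le C(K^{-\lambda}+K^{\lambda-1}).\label{e.tail}
\end{gather}

Condition $\mu_s$ on $\theta_Q$ and on the energies outside $Q$. Let $\varphi_Q$ be the square root of the conditional density with respect to $\la\cdot\ra_{Q,\theta_Q}$. Since the blocks are disjoint,
\begin{equation}\label{e.blockdiss}
4N^2\av{|Q|^{-1}\cE_{Q,\theta}(\varphi_Q)}\le\cI(t).
\end{equation}

\begin{lemma}[Local equilibrium]\label{l.loc}
Suppose that $F_Q$ depends only on time and on the energies in $Q$, and that $|F_Q|\le C\theta_Q^\lambda$ for some $\lambda\in(0,1)$. Then $\av{F-\la F\ra_{Q,\theta}}=o(1)$.
\end{lemma}

\begin{proof}
If $\varphi\ge0$ and $\la\varphi^2\ra=1$, then $\la|\varphi^2-1|\ra^2\le4\la(\varphi-1)^2\ra\le8\la(\varphi-\la\varphi\ra)^2\ra$. By Proposition~\ref{p.poinc} and \eqref{e.blockdiss}, the blocks with $\theta_Q\in[1/K,K]$ contribute at most $C(\ell,K)/N$. The others are controlled by \eqref{e.tail}. Let $N\to\infty$ and then $K\to\infty$.
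\end{proof}

\begin{lemma}\label{l.R}
With $R(\theta,T):=\theta/T-1-\log(\theta/T)$, we have
\[
\frac{\ell^d}{N^d}\sum_Q\mu_t\big[R(\theta_Q,T_t(X_Q))\big]+N^{-d}\sum_{x\ \mathrm{leftover}}\mu_t[\eta_x]\le Ch(t)+o(1).
\]
\end{lemma}

\begin{proof}
For constant $T$, the Chernoff bound gives $\pi_T[R(\theta_Q,T)>r]\le2e^{-\gamma|Q|r}$, and so $\pi_T[e^{\gamma|Q|R/2}]\le3$. The marginal of $\pi^N_{T_t}$ on $Q$ has a density with respect to $\pi_{T_t(X_Q)}$ whose $L^2$ norm tends to $1$ as $N\to\infty$, uniformly in $Q$ and $t$. Hence $\pi^N_{T_t}[e^{\gamma|Q|R/4}]\le2$ for large $N$. Also $\pi^N_{T_t}[e^{c\eta_x}]\le2$ for some $c>0$. The entropy inequality and independence complete the proof.
\end{proof}

We now apply both parts of Lemma~\ref{l.dyn} to \eqref{e.h}. By \eqref{e.CS}, replacing $N(\beta_y-\beta_x)$ with $(\nabla\beta)_b$ costs $O(1/N)$. The energy of the leftover sites is bounded by Lemma~\ref{l.R}. Since $h(0)\to0$, we obtain the entropy balance
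\begin{equation}\label{e.balance}
h(t)+\cI(t)\le\cJ(t,\nabla\beta)+\av{\gamma\,\partial_s\beta\,(\theta-T)}+C\int_0^th(s)\,ds+o(1).
\end{equation}
Each of the next two steps uses half of the dissipation on the left side.

\subsection{Step 2: upper bound on the current}

\begin{proposition}\label{p.current}
For every smooth vector field $\zeta$,
\[
\cJ(t,\zeta)\le\frac12\cI(t)+\frac12\av{\ab\theta^\alpha|\zeta|^2}+o(1).
\]
\end{proposition}

\begin{proof}
Fix $\delta>0$ and set $\Psi_s:=\sum_Q\Psi_{Q,\zeta(s,X_Q)}$, with the functions of Lemma~\ref{l.primal}. The derivatives $\partial_{\eta_x}\Psi_s$ are bounded uniformly in $\ell$ and $N$. By homogeneity, $|\Psi_s|+|\partial_s\Psi_s|\le C_\delta\sum_x\eta_x$. Thus \eqref{e.weak} and \eqref{e.apriori} give
\[
N^{1-d}\int_0^t\sum_b\pi[a_b\nabla_b\Psi_s\nabla_bf_s]\,ds=O(1/N).
\]
We may therefore add $\nabla_b\Psi_s$ to $\zeta_b$ in the definition of $\cJ$. By \eqref{e.CS},
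\[
\cJ(t,\zeta)\le\frac12\cI(t)+\frac1{2N^d}\int_0^t\sum_b\mu_s\big[a_b(\zeta_b+\nabla_b\Psi_s)^2\big]\,ds+o(1).
\]
The integrand is at most $C_\delta(\eta_x+\eta_y)^\alpha$. By \eqref{e.ext}, we can discard the exterior bonds. Within each block, we can replace $\zeta$ by its value at $X_Q$. Lemma~\ref{l.loc} then replaces the average over the block by its canonical expectation, which is at most $(\ab+\delta)\theta_Q^\alpha|\zeta(s,X_Q)|^2$ by Lemma~\ref{l.primal}. Since $\av{\theta^\alpha}\le C$ and $\delta$ is arbitrary, the result follows.
\end{proof}

\subsection{Step 3: lower bound on the dissipation}

\begin{proposition}\label{p.diss}
Let $\chi$ be a smooth vector field whose normal component vanishes on each face of $[0,1]^d$. Then
\[
\av{-G(\theta)\,\nabla\cdot\chi-\frac{\sigma(\theta)^2|\chi|^2}{2\ab\theta^\alpha}}\le\frac12\cI(t)+o(1).
\]
\end{proposition}

\begin{proof}
We evaluate in two ways the quantity
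\[
\mathcal X:=N^{1-d}\int_0^t\sum_b\chi_b\,\pi[Y_b\nabla_bf_s]\,ds.
\]
First use \eqref{e.ibp} and sum by parts. Since $g$ is bounded and the normal component of $\chi$ vanishes on the boundary,
\[
\mathcal X=-N^{-d}\int_0^t\sum_x(\nabla\cdot\chi)(s,x/N)\,\mu_s[g(\eta_x)]\,ds+O(1/N).
\]
As $g(r)\le\sqrt r$, Lemma~\ref{l.loc} applies to the block averages of $g$. By \eqref{e.indep} and $|rg'(r)|\le1$, we have $|\la g(\eta_x)\ra_{Q,\theta}-G(\theta)|\le\pi[|\log\theta_Q|]$ for all $\theta$, and this tends to zero as $\ell\to\infty$. Hence
\begin{equation}\label{e.X}
\mathcal X=-\av{G(\theta)\,\nabla\cdot\chi}+o(1).
\end{equation}

For the second evaluation, fix $K>1$. In $\mathcal X$, discard the exterior bonds and the blocks with $\theta_Q\notin[1/K,K]$, and replace $\chi$ by $q:=\chi(s,X_Q)$ in each block. We bound the errors by \eqref{e.CS}, with $\xi_b$ a multiple of $Y_b/a_b$, and then by \eqref{e.Ybound}, \eqref{e.ext} and \eqref{e.tail} with $\lambda=1-\alpha$. Using \eqref{e.ibp} on each simplex, we get
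\[
\mathcal X\le\av{\mathbf 1_{\{\theta\in[1/K,K]\}}\frac N{|Q|}\la W\varphi_Q^2\ra_{Q,\theta}}+\ep_K+o(1),
\]
where $\ep_K\to0$ as $K\to\infty$, and
\[
W:=\sum_{b=(x,y)\subset Q}q_b\big(g(\eta_y)-g(\eta_x)\big).
\]

We work on one simplex and drop the indices. The function $W$ has mean zero and is bounded by $C\ell^d$. With $c:=\la\varphi\ra\le1$,
\[
N\la W\varphi^2\ra=\la W\cdot2cN\varphi\ra+N\la W(\varphi-c)^2\ra.
\]
For the first term, use \eqref{e.ibp} and test $\nu^*$ with $2cN\varphi$. For the second, use Proposition~\ref{p.poinc}. This gives
\[
N\la W\varphi^2\ra\le|Q|\,\nu^*(Q,\theta,q)+\big(2N^2+C(\ell,K)N\big)\cE(\varphi).
\]
By \eqref{e.blockdiss} and Theorem~\ref{t.dual},
\[
\mathcal X\le\av{\frac{\sigma(\theta)^2|\chi|^2}{2\ab\theta^\alpha}}+\frac12\cI(t)+\ep_K+o(1).
\]
We compare with \eqref{e.X} and let $K\to\infty$.
\end{proof}

\subsection{Step 4: conclusion}
Choose
\[
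\chi:=\frac{\kappa(T)\nabla T}{\sigma(T)}=-\frac{\ab T^\alpha\nabla\beta}{\sigma(T)}.
\]
This field is admissible in Proposition~\ref{p.diss}, by the Neumann condition. Inserting Propositions~\ref{p.current} and~\ref{p.diss} into \eqref{e.balance}, we find
\begin{equation}\label{e.gron}
h(t)\le\av{F(\theta)}+C\int_0^th(s)\,ds+o(1),
\end{equation}
where, leaving the space and time variables implicit,
\[
F(\theta):=\gamma\,\partial_s\beta\,(\theta-T)+\frac12\ab\theta^\alpha|\nabla\beta|^2+G(\theta)\,\nabla\cdot\chi+\frac{\sigma(\theta)^2|\chi|^2}{2\ab\theta^\alpha}.
\]
At $\theta=T$, the second and fourth terms are equal. By \eqref{e.sigma}, $\nabla(G(T))\cdot\chi=\ab T^\alpha|\nabla\beta|^2$. Thus $F(T)=\nabla\cdot(G(T)\chi)$, which has zero integral over $[0,1]^d$.

In $F'(T)$, the two contributions from differentiating $\theta^\alpha$ cancel. What remains is
\begin{align*}
F'(T)&=\gamma\,\partial_s\beta+T^{-2}\big(\sigma(T)\nabla\cdot\chi+\sigma'(T)\nabla T\cdot\chi\big)\\
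&=T^{-2}\big(-\gamma\,\partial_sT+\nabla\cdot(\kappa(T)\nabla T)\big)=0,
\end{align*}
by \eqref{e.heat}. The function $F$ is smooth on $(0,\infty)$ and satisfies $|F(\theta)|\le C(1+\theta)$, while $T$ stays in a compact subset of $(0,\infty)$. It follows that
\[
F(\theta)\le F(T)+CR(\theta,T)\qquad\text{for all }\theta>0.
\]
Lemma~\ref{l.R} and \eqref{e.gron} now give $h(t)\le C\int_0^th(s)\,ds+o(1)$, with $C$ independent of $\ell$ and $N$. Gronwall's lemma proves \eqref{e.main1}.

If $\widetilde F$ is continuous in space, time and $\theta$, and $|\widetilde F(\theta)|\le C(1+\theta)$, then $|\widetilde F(\theta)-\widetilde F(T)|\le\delta+C_\delta R(\theta,T)$ for each $\delta>0$. By Lemma~\ref{l.R} and \eqref{e.main1}, we can thus replace $\theta$ by $T$ in all block averages of such functions. This proves \eqref{e.main2}.

Finally, fix $t$ and write $\|\zeta\|^2:=\int_0^t\int_{[0,1]^d}\ab T^\alpha|\zeta|^2$. After the same replacement, \eqref{e.balance} and Propositions~\ref{p.diss} and~\ref{p.current} read
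\begin{gather*}
\cI(t)\le\cJ(t,\nabla\beta)+o(1),\qquad \|\nabla\beta\|^2\le\cI(t)+o(1),\\
\cJ(t,\zeta)\le\tfrac12\cI(t)+\tfrac12\|\zeta\|^2+o(1).
\end{gather*}
Apply the last inequality to $\nabla\beta+\delta\zeta$, with $\delta\in\R$. The first two then yield
\[
\delta\,\cJ(t,\zeta)\le\tfrac12\|\nabla\beta+\delta\zeta\|^2-\tfrac12\|\nabla\beta\|^2+o(1).
\]
Let $N\to\infty$, divide by $\delta$, and let $\delta\to0$ from each side. Since $\ab T^\alpha\nabla\beta=-\kappa(T)\nabla T$, we obtain \eqref{e.main3}. This completes the proof of Theorem~\ref{t.main}. \qed

\appendix

\section{Elementary properties of the energy diffusion}

\begin{lemma}\label{l.cut}
The space $C_c^\infty(\Sigma_{Q,\theta})$ is dense in $H^1(Q,\theta)$. For every local polynomial $\Phi$, the form $D\Phi$ lies in the closure of $D\cC$ in $\cH_a$.
\end{lemma}

\begin{proof}
Let $\vartheta\in C_c^\infty(\R)$ equal $1$ near $0$. For a finite set $U$, put $\vartheta_k:=\prod_{x\in U}\vartheta(k^{-1}\log\eta_x)$. These functions tend to $1$ boundedly, and \eqref{e.a} gives
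\[
a_b(\nabla_b\vartheta_k)^2\le\frac C{k^2}\,\frac{(\eta_x+\eta_y)^\alpha}{\eta_x\eta_y}.
\]
Since $\gamma>1$, the last fraction times any polynomial is integrable under $\pi$ and under the canonical measures. Hence $D(\vartheta_k\Phi)\to D\Phi$ in $\cH_a$ if $\Phi$ depends only on the sites of $U$. For the first claim, we truncate a given function, multiply it by $\vartheta_k$ with $U=Q$, and mollify.
\end{proof}

On each simplex $\Sigma_{Q_N,\theta}$, the operator \eqref{e.gen} is symmetric and elliptic, with smooth coefficients. The diffusion killed at the boundary is associated with the closure of $\cE_{Q_N,\theta}$ on $C_c^\infty$, see \cite{FOT}. By Lemma~\ref{l.cut}, the domain of this closure is $H^1(Q_N,\theta)$. It contains the constants, so the process started from almost any point never reaches the boundary. Integrating over $\theta$ gives a conservative symmetric semigroup on $L^2(\pi)$, with Dirichlet form $\sum_b\pi[a_b(\nabla_bu)^2]$.

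\begin{lemma}\label{l.dyn}
If $H(\mu_0\,|\,\pi)<\infty$, then $H(\mu_t\,|\,\pi)+N^d\cI(t)\le H(\mu_0\,|\,\pi)$. Suppose moreover that $\Psi_s(\eta)$ is smooth, has bounded gradient in $\eta$, and satisfies $|\Psi_s|+|\partial_s\Psi_s|\le C(1+\sum_x\eta_x)$. Then
\begin{equation}\label{e.weak}
\mu_t[\Psi_t]-\mu_0[\Psi_0]=\int_0^t\Big(\mu_s[\partial_s\Psi_s]-N^2\sum_b\pi[a_b\nabla_b\Psi_s\nabla_bf_s]\Big)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $f_0$ is bounded. Then $f_s$ lies in the domain of the generator for $s>0$, and $\Psi_s$ lies in the domain of the form. This gives \eqref{e.weak}. The entropy bound follows by differentiating $\pi[(f_s+\delta)\log(f_s+\delta)]$ and letting $\delta\to0$.

In general, let $f^k_s$ be the evolution of $f_0\wedge k$, which increases to $f_s$. By the entropy bound, $\sqrt{a_b}\,\nabla_b\sqrt{f^k}$ converges weakly to $\sqrt{a_b}\,\nabla_b\sqrt f$ in $L^2(ds\otimes\pi)$, and the bound passes to the limit by lower semicontinuity. The mean energy is finite, so $\sqrt{a_bf^k}$ converges strongly in the same space. Hence \eqref{e.weak} also passes to the limit.
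\end{proof}

\section{Coupled geodesic flows}

Let $\mathsf g^t$ be the unit-speed geodesic flow of $M$. We view $V$ as a function of two unit covectors and set
\[
\mathsf C(t,t'):=\mathbb E\big[V\cdot V\circ(\mathsf g^t\times\mathsf g^{t'})\big],
\]
where the expectation is taken under the product of the normalized Liouville measures. We use the main theorem of Dolgopyat and Liverani \cite{DL} in the following form.

\begin{theorem}[\cite{DL}]\label{t.DL}
Let $M$ and $V$ be as in Section~\ref{s.main}. Fix $N$ and positive initial energies, and draw the positions and directions independently from the Liouville measure. As $\ep\to0$, the process $(\frac12|\mathsf p_x(t/\ep^2)|^2)_{x\in Q_N}$ generated by \eqref{e.ham} converges in law to the diffusion \eqref{e.gen}. Here $\gamma=n/2$ and, up to a positive constant factor,
\begin{equation}\label{e.GK}
a(r,s)=-r\int_\R(\partial_1^2\mathsf C)(\sqrt{2r}\,t,\sqrt{2s}\,t)\,dt.
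\end{equation}
\end{theorem}

The behavior of this coefficient is studied in \cite{DL}. We check the properties that we need, including strict positivity.

\begin{lemma}\label{l.geo}
The function \eqref{e.GK} satisfies the assumptions of Section~\ref{s.main} with $\alpha=1/2$.
\end{lemma}

\begin{proof}
Write $V=V_0+U(\mathsf q)+U(\mathsf q')$, where $V_0\ne0$ has mean zero in each variable. The terms involving $U$ add to $\mathsf C$ a function of $t$ and a function of $t'$, which do not contribute to \eqref{e.GK}. We may thus assume that $V=V_0$.

The geodesic flow mixes H\"older functions exponentially fast \cite{Liv}. Expanding $V$ in products of Laplace eigenfunctions, we see that $\mathsf C$ is a Schwartz function. It is positive definite, so its Fourier transform $\widehat{\mathsf C}$ is nonnegative. Fourier inversion gives, for some $c>0$,
\[
a(r,s)=c\,rs\int_\R\lambda^2\,\widehat{\mathsf C}(\sqrt{2s}\,\lambda,-\sqrt{2r}\,\lambda)\,d\lambda.
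\]
The integral is symmetric and homogeneous of degree $-3/2$ in $(r,s)$. It is smooth on $(0,\infty)^2$ and continuous on $[0,\infty)^2\setminus\{0\}$. If $\widehat{\mathsf C}(0,0)>0$, it is also positive on this set, and \eqref{e.a} follows by compactness.

For smooth mean-zero functions on $M$, let $\Pi(U,U'):=\int_\R\mathbb E[U\cdot U'\circ\mathsf g^t]\,dt$. If $\Pi(U,U)=0$, then $U$ is an $L^2$ coboundary for the flow. By Liv\v sic's theorem \cite{Livsic}, it integrates to zero over every closed geodesic. In negative curvature, a smooth function on $M$ with this property vanishes \cite{CS}. So $\Pi$ is positive definite.

Now $\widehat{\mathsf C}(0,0)=(\Pi\otimes\Pi)(V,V)$. If this were zero, the Cauchy--Schwarz inequality would give $(\Pi\otimes\Pi)(V,U\otimes U')=0$ for all $U,U'$. Using the definiteness of $\Pi$ in one variable and then in the other, we would get $V=0$, a contradiction.
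\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.ham}]
The initial energies have law $\pi^N_{T_0}$. Given the energies, the positions and directions are independent and Liouville distributed. By Theorem~\ref{t.DL} and dominated convergence, the energies at time $N^2t/\ep^2$ converge in law to $\mu_t$ as $\ep\to0$, where $\mu_0=\pi^N_{T_0}$. By Lemma~\ref{l.geo}, Theorem~\ref{t.main} applies with $\alpha=1/2$, and \eqref{e.main2} gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.

\bibitem{AS} S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.

\bibitem{BLR} F. Bonetto, J. L. Lebowitz and L. Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}. Imperial College Press, 2000.

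\bibitem{BK} J. Bricmont and A. Kupiainen. Diffusion in energy conserving coupled maps. \emph{Comm. Math. Phys.} 321, 2013.

\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla. Heat equation from a deterministic dynamics. arXiv:2310.13338.

\bibitem{CS} C. Croke and V. Sharafutdinov. Spectral rigidity of a compact negatively curved manifold. \emph{Topology} 37, 1998.

\bibitem{DHM} Y. Deng, Z. Hani and X. Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.

\bibitem{DL} D. Dolgopyat and C. Liverani. Energy transfer in a fast-slow Hamiltonian system. \emph{Comm. Math. Phys.} 308, 2011.

\bibitem{FS} M. Fathi and M. Simon. The gradient flow approach to hydrodynamic limits for the simple exclusion process. In \emph{From Particle Systems to Partial Differential Equations III}. Springer, 2016.

\bibitem{FG} C. Franceschini and C. Giardin\`a. Stochastic duality and orthogonal polynomials. In \emph{Sojourns in Probability Theory and Statistical Physics III}. Springer, 2019.

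\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. Second edition, de Gruyter, 2011.

\bibitem{FGW} T. Funaki, C. Gu and H. Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234.

\bibitem{FUY} T. Funaki, K. Uchiyama and H.-T. Yau. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. In \emph{Nonlinear Stochastic PDEs}. Springer, 1996.

\bibitem{GG} P. Gaspard and T. Gilbert. Heat conduction and Fourier's law by consecutive local mixing and thermalization. \emph{Phys. Rev. Lett.} 101, 2008.

\bibitem{GKRV} C. Giardin\`a, J. Kurchan, F. Redig and K. Vafayi. Duality and hidden symmetries in interacting particle systems. \emph{J. Stat. Phys.} 135, 2009.

\bibitem{GGM} A. Giunti, C. Gu and J.-C. Mourrat. Quantitative homogenization of interacting particle systems. \emph{Ann. Probab.} 50, 2022. arXiv:2011.06366.

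\bibitem{GKS} A. Grigo, K. Khanin and D. Sz\'asz. Mixing rates of particle systems with energy exchange. \emph{Nonlinearity} 25, 2012.

\bibitem{LSU} O. Ladyzhenskaya, V. Solonnikov and N. Ural'tseva. \emph{Linear and Quasilinear Equations of Parabolic Type}. Amer. Math. Soc., 1968.

\bibitem{Liv} C. Liverani. On contact Anosov flows. \emph{Ann. of Math.} 159, 2004.

\bibitem{LO} C. Liverani and S. Olla. Toward the Fourier law for a weakly interacting anharmonic crystal. \emph{J. Amer. Math. Soc.} 25, 2012.

\bibitem{LOS} C. Liverani, S. Olla and M. Sasada. Diffusive scaling in energy Ginzburg--Landau dynamics. arXiv:1509.06116.

\bibitem{Livsic} A. N. Liv\v sic. Cohomology of dynamical systems. \emph{Math. USSR Izv.} 6, 1972.

\bibitem{Nel} E. Nelson. The free Markoff field. \emph{J. Funct. Anal.} 12, 1973.

\bibitem{Qua} J. Quastel. Diffusion of color in the simple exclusion process. \emph{Comm. Pure Appl. Math.} 45, 1992.

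\bibitem{SS} E. Sandier and S. Serfaty. Gamma-convergence of gradient flows with applications to Ginzburg--Landau. \emph{Comm. Pure Appl. Math.} 57, 2004.

\bibitem{Sas} M. Sasada. Spectral gap for stochastic energy exchange model with nonuniformly positive rate function. \emph{Ann. Probab.} 43, 2015.

\bibitem{Savu} A. Savu. Closed and exact functions in the context of Ginzburg--Landau models. \emph{Canad. J. Math.} 60, 2008.

\bibitem{Var} S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic Problems in Probability Theory}. Longman, 1993.

\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22, 1991.

\end{thebibliography}

\end{document}
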